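\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{ourthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fom}{\mathscr F_{\omega}}
\newcommand{\gM}{\mathscr M_{\omega}}
\newcommand{\gA}{\mathscr A}
\newcommand{\ID}{\mathrm{Id}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\ii}{^{-1}}

\title{Analytic classification of weakly attracting\\ elliptic fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
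We classify up to analytic conjugacy the analytic local diffeomorphisms of $(\R^2,0)$ whose linear part is an irrational rotation, which are not formally conservative, and whose first Birkhoff coefficient is not zero. There is no arithmetic condition on the rotation number, and the twist may dominate the attraction. The invariants are the Fourier coefficients of finitely many transition maps. They decide, in particular, whether a convergent normalization or geometric normalization exists. When the twist does not dominate, which is the generic case, we determine the moduli space for Bruno rotation numbers and prove that this description fails for all other irrational numbers. We also obtain smooth normalizations, and explicit maps, such as $e^{2\pi i\om}z(1+\Re z)$, whose invariant formal foliation diverges for every irrational~$\om$.
\end{abstract}

\tableofcontents

\section{Weak attraction and small divisors}\label{secintro}

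Fix an irrational number $\om$ and set $\la=e^{2\pi i\om}$. As in \cite{CSW}, $\Fom$ stands for the set of formal diffeomorphisms
\[
F(z)=\la z+\sum_{a+b\ge2}F_{ab}z^a\bar z^b
\]
of $(\R^2,0)\equiv(\C,0)$. We use the same letter for the complex extension $(z,w)\mapsto(F(z,w),\tilde F(z,w))$, where $\tilde f(z,w)=\overline{f(\bar w,\bar z)}$. We write $u=zw$, so that $u=|z|^2$ on the real plane. Conjugacies are real but need not be tangent to the identity. Their linear parts are automatically $\C$-linear.

A \emph{normalization} of $F$ is a formal tangent-to-identity conjugacy to a normal form $G(z)=\la z(1+c_1u+c_2u^2+\cdots)$. For a \emph{geometric normalization} one only asks that $|G|^2$ be a series $\Gamma(u)$. If $\Gamma=\ID$, then $F$ is called formally conservative, a condition of infinite codimension. Otherwise $\Gamma(u)=u+au^{k+1}+\cdots$ with $a\ne0$, and $k$ is the \emph{order} of $F$. Passing to $F\ii$ and $-\om$ if necessary, we may assume $a<0$. We then call $F$ \emph{weakly attracting}. The generic case is $\Re c_1\neq0$, that is, $k=1$.

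\begin{definition}
Let $k\ge1$, $\mu\in\R$ and $p(u)=p_1u+\dots+p_ku^k\in\R[u]$. The corresponding \emph{model} $N$ is the composition of $z\mapsto\la z$ with the time-one map of
\[
\dot z=z\,\frac{-\frac12u^k+2\pi i\,p(u)}{k-\mu u^k}.
\]
It has \emph{weak twist} if $p(u)=p_ku^k$, and \emph{strong twist} if $k\ge2$ and $p_1\ne0$. In these two cases we call it \emph{regular}, and we set $J=k$ and $J=2k-2$ respectively.
\end{definition}

A weakly attracting $F$ is formally conjugate to exactly one model (Lemma~\ref{lemformal}). This model is regular whenever $c_1\ne0$, and also whenever $k\le2$. The non-regular models thus occur in codimension three.

Chenciner, Sauzin and Wei \cite{CSW} proved that geometric normalizations are generically divergent. With Sun \cite{CSSW}, they had proved that normalizations are generically divergent even when a geometric normalization converges. They asked what characterizes divergence, and what parts are played by weak attraction and by the Bruno condition $\sum q_n\ii\log q_{n+1}<\infty$ on the convergents of $\om$. Our answer is a classification in the manner of \'Ecalle and Voronin \cite{E,V}.

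The complex extension of $F$ is a one-resonant germ in the sense of Bracci and Zaitsev \cite{BZ}, and weak twist is their non-degeneracy condition. In that case, attracting basins and Fatou coordinates on them were constructed without any arithmetic assumption \cite{BZ,BRS,Re}. Holomorphic invariants of resonant germs go back to \'Ecalle \cite{E} and, for vector fields, to Martinet and Ramis \cite{MR} and Stolovitch \cite{St}. The closest result is the recent theorem of Chatal and Stolovitch \cite{CS}. They classify non-degenerate, parabolically attracting one-resonant germs of $(\C^n,0)$ by cocycles of sectorial automorphisms, under a Diophantine condition. In our setting this covers weak twist with $\om$ Diophantine.

We remove the arithmetic condition altogether. We also treat strong twist, which is the situation at the degenerate Hopf bifurcation of maps. There the complex orbits of the model typically leave every small neighbourhood of the origin, and Fatou coordinates no longer suffice.

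Let $F\in\Fom$ be analytic and let $\ph$ be a formal conjugacy from $F$ to a regular model $N$. In Section~\ref{seccharts} we attach to $(F,\ph)$ maps $W_0,\dots,W_{J-1}$ which commute with $N$. In coordinates $(t,y)$ where $N(t,y)=(t+1,y+\om)$, they read
\begin{equation}\label{eqW}
W_j(t,y)=(t,y)+\sum_{(m,n)\in Z_j}C^j_{mn}\,e^{2\pi i((m-n\om)t+ny)},\qquad C^j_{mn}=(A^j_{mn},B^j_{mn})\in\C^2 .
\end{equation}
Here $Z_j$ is one of the two sets $\{(m,n)\in\Z^2\mid\pm(m-n\om)>0\}$; for weak twist the sign is $(-1)^j$. We denote the family of all these coefficients by $C(F,\ph)$.

\begin{ourthm}\label{thmA}
Let $\om$ be any irrational number. Let $F,F'\in\Fom$ be analytic, with formal conjugacies $\ph,\ph'$ to the same regular model.
\begin{enumerate}[(i)]
\item The series $\ph'^{-1}\circ\ph$ converges if and only if $C(F,\ph)=C(F',\ph')$.
\item $F$ and $F'$ are analytically conjugate if and only if there is $(\alpha,\beta)\in\R^2/\Z^2$ such that
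\[
C^j_{mn}(F',\ph')=e^{2\pi i(m\alpha+n\beta)}\,C^j_{mn}(F,\ph)\qquad\text{for all }j,m,n.
\]
\item $F$ has a convergent normalization if and only if $C^j_{mn}=0$ whenever $n\ne0$.
\item $F$ has a convergent geometric normalization if and only if $A^j_{mn}=0$ whenever $n\ne0$.
\end{enumerate}
\end{ourthm}

For $k=1$, point (iv) has a dynamical meaning, which answers the first part of Question~2 of \cite{CSW}. An open subset of $\C^2$ consists of orbits homoclinic to the origin. It carries two invariant foliations, one defined by the future and one by the past. The invariant formal foliation converges exactly when these two coincide.

Arithmetic reappears when one asks which invariants occur. For a model with weak twist, let $\gM$ be the vector space of all families $(C^j_{mn})$ such that, for some $K$,
\begin{equation}\label{eqM}
|C^j_{mn}|\le K^{1+|n|+|\delta|}\,\big(|\delta|/|n|\big)^{|n|/2k},\qquad\delta=m-n\om .
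\end{equation}
The last factor is $1$ if $n=0$.

\begin{ourthm}\label{thmB}
Fix a model with weak twist, for instance any model of order $1$.
\begin{enumerate}[(i)]
\item For every irrational $\om$, each element of $\gM$ is of the form $C(F,\ph)$.
\item All the families $C(F,\ph)$ belong to $\gM$ if and only if $\om$ is a Bruno number.
\end{enumerate}
For Bruno $\om$, the analytic classes in the given formal class are therefore in bijection with $\gM/(\R^2/\Z^2)$.
\end{ourthm}

The proof of Theorem~\ref{thmA} uses the following simpler fact, obtained by a classical argument on flat perturbations (compare \cite{T}). It settles Questions~5 and~6 of \cite{CSW} for all germs that are not formally conservative.

\begin{ourthm}\label{thmC}
Let $F$ be a $C^\infty$ germ whose Taylor series is a weakly attracting element of $\Fom$. Each formal conjugacy from $F$ to its model is the Taylor series of a unique $C^\infty$ conjugacy. If $F$ is analytic, this conjugacy is analytic outside the origin.
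\end{ourthm}

Finally, divergence can be established for individual maps.

\begin{ourthm}\label{thmD}
Suppose that $F\in\Fom$ has an entire complex extension and is not formally linearizable. All its normalizations diverge in each of the following cases:
\begin{enumerate}[(i)]
\item $F$ is a polynomial map of $\C^2$ whose part of highest degree vanishes only at $0$;
\item $F(z)=\la zQ(z,\bar z)$ with $Q(z,0)\not\equiv1$.
\end{enumerate}
If in case (ii) one has $Q=A^{1+ib}$ near $0$, with $A$ a real series, $A(0)=1$ and $b\in\R$, then all geometric normalizations diverge as well.
\end{ourthm}

This yields the example requested in Question~1 of \cite{CSW}, for every irrational $\om$. It also shows that the family in their Question~3 has no exceptional parameter (see Section~\ref{secex}).

\subsubsection*{Method and plan of the article.}

\begin{enumerate}[--]
\item Section~\ref{secmodels} treats the formal and smooth classifications.
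\item Section~\ref{seccharts} constructs canonical conjugacies to the model on domains which cover a cone $|z|\asymp|w|$. We stay away from the coordinate axes, where the small divisors act. The key point is a bounded solution of a difference equation, with a bound independent of $\om$ and of the Fourier mode.
\item Section~\ref{seccomplete} shows that the cone is enough to decide convergence, and proves Theorem~\ref{thmA}.
\item Section~\ref{secmoduli} proves Theorem~\ref{thmB}, using a preparation given in the appendix.
\item Section~\ref{secentire} proves Theorem~\ref{thmD} by potential theory.
\item Section~\ref{secquest} lists the cases left open.
\end{enumerate}

\section{Formal and smooth models}\label{secmodels}

\subsection{Coordinates in which the model is a translation}

Write $z=re^{2\pi i\theta}$, $w=re^{-2\pi i\theta}$, so that $u=r^2$. We regard $(\log r,\theta)$ as a point of $\C\times\C/\Z$, with $|r|$ small and $\arg u$ in a bounded interval. A \emph{cone} is a set on which $\Im\theta$ is bounded; there $|z|\asymp|w|\asymp|r|$. Given a model, put
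\begin{equation}\label{eqty}
t=u^{-k}+\mu\log u,\qquad P=\sum_{j<k}\frac{p_j}{k-j}u^{j-k}-p_k\log u,\qquad y=\theta-P .
\end{equation}
Then
\[
N(t,y)=(t+1,y+\om),\qquad \frac{dP}{dt}=\vartheta(u):=\frac{p(u)}{k-\mu u^k}.
\]
The vector fields $\partial_t$ and $\partial_y$ extend holomorphically to a neighbourhood of $0$ in $\C^2$ and vanish at $0$. Hence the translations $S_{a,b}(t,y)=(t+a,y+b)$ are holomorphic germs, and they are real if $a$ and $b$ are.

The \emph{displacement} of a map is its difference with the identity in the coordinates $(t,y)$. Distances and neighbourhoods of a given size also refer to these coordinates, with the maximum norm.

\begin{lemma}\label{lemformal}
(i) A weakly attracting $F\in\Fom$ is formally conjugate to a unique model $N$. The conjugacy is unique up to left composition with a real translation.

(ii) If $F=N+O(|z|^{10k+1})$, exactly one of these conjugacies is $\ID+O(|z|^{2k+2})$.
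\end{lemma}

\begin{proof}
(i) Start from a normal form $(u,\theta)\mapsto(\Gamma(u),\theta+\om+n(u))$. After a homothety, $\Gamma=u-u^{k+1}/k+\cdots$. Consider $\Delta Q=Q\circ\Gamma-Q$ on $\R((u))\oplus\R\log u$. Since
\[
\Delta u^j=-\tfrac jk u^{j+k}+\cdots,\qquad\Delta\log u=-\tfrac1ku^k+\cdots,
\]
its image is $\R((u))$ and its kernel is $\R$.

A solution of $\Delta T=1$ has leading term $u^{-k}$; let $\mu$ be its coefficient of $\log u$. The implicit function theorem gives $T=t\circ g$ with $g(u)=u+\cdots$. The change of variable $z\mapsto z(g(u)/u)^{1/2}$ reduces us to $T=t$. Next, $\Delta Q=n$ has a solution $Q=P+q$, with $P$ as in \eqref{eqty} and $q\in u\R[[u]]$. The change $z\mapsto ze^{-2\pi iq(u)}$ leads to a model.

A conjugacy between normal forms commutes with their common semisimple part $z\mapsto\la z$, hence with all rotations. It thus reads $(u,\theta)\mapsto(g(u),\theta+q(u))$. If it conjugates the models with data $(t,P)$ and $(t_1,P_1)$, then $t_1\circ g-t$ and $q+P-P_1\circ g$ lie in $\ker\Delta$. The first condition gives $t_1=t$ and $g=u+O(u^{k+1})$. Then $P_1\circ g-P_1$ is a power series, so the second gives $P_1=P$. Together they say that the conjugacy is a translation.

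(ii) We may start from a normalization $\ID+O(|z|^{10k+1})$. Then $\Delta t-1$ and $\Delta P-n$ are $O(u^{4k})$, so we can take $T-t$ and $q$ to be $O(u^{3k})$. The resulting conjugacy is $\ID+O(|z|^{6k+1})$. A translation of the form $\ID+O(|z|^{2k+2})$ is the identity.
\end{proof}

We call \emph{prepared} an analytic germ $F=N+O(|z|^{10k+1})$, and we equip it with the conjugacy given by (ii). Any pair $(F,\ph)$ with $F$ analytic is brought to this form by an analytic change of variable which has the same $10k$-jet as $\ph$.

On a cone, an error $O(|z|^{M+1})$ in a diffeomorphism with $\C$-linear derivative produces an error $O(|t|\,|r|^M)$ in the coordinates $(t,y)$. Since $|t|\asymp|r|^{-2k}$, a prepared germ satisfies
\begin{equation}\label{eqE}
F(t,y)=N(t,y)+E(t,y),\qquad E=O(|t|^{-4})\quad\text{on every cone.}
\end{equation}
Likewise, a germ $\ID+O(|z|^{2k+2})$ has displacement $O(|r|)$ on every cone.

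\subsection{Proof of Theorem~\ref{thmC}}

A conjugacy $\Phi$ from $F$ to $N$, whose displacement tends to $0$ as $t\to+\infty$ on the real plane, satisfies there
\begin{equation}\label{eqlim}
\Phi=\lim_{l\to+\infty}N^{-l}\circ F^l=\ID+\sum_{l\ge0}E\circ F^l,\qquad E=F-N .
\end{equation}

By Borel's lemma we may assume that $F$ and $N$ have the same Taylor series and that the given formal conjugacy is $\ID$. Uniqueness then follows from \eqref{eqlim}. For existence, note that $E$ and all its derivatives decrease faster than any power of $t$, and that $t\circ F^l\ge t+l/2$ for large $t$. By induction on $q\ge1$,
\[
D^qF^{l+1}=(I+DE\circ F^l)\,D^qF^l+O\big((t+l)^{-2}\big),
\]
and $D^qF^l$ is bounded uniformly in $l$. So the sum in \eqref{eqlim} decreases rapidly with all its derivatives. In the variable $z$, it defines a smooth conjugacy infinitely tangent to the identity.

If $F$ is analytic, we instead assume it prepared. The smooth conjugacy is still given by \eqref{eqlim}. The set $\{\Re t>R,\ |\Im t|<2,\ |\Im y|<2\}$ lies in a cone, because $\vartheta$ is bounded. By \eqref{eqE}, for large $R$ the series converges uniformly on $\{\Re t>R,\ |\Im t|<1,\ |\Im y|<1\}$. Its sum is therefore analytic. \qed

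\section{Canonical charts and their transition maps}\label{seccharts}

In this section $N$ is regular and $F$ is prepared.

\subsection{The domains}

For $j\in\Z$, \emph{ray $j$} is the ray $\arg u=-j\pi/J$. We put $h=\Im P$, so that $\Im\theta=\Im y+h$.

Let $\eta$ be large, and let $R$ be large in terms of $\eta$, $j$ and $F$. We define a domain $D=D_j(\eta,R)$, its projection $\Pi$ to the $t$-plane, and a direction $\epsilon=\pm1$. The determination of $u$ on $\Pi$ is the one which contains the end of ray $j$.

\begin{enumerate}[(a)]
\item \emph{Weak twist.} Set $\epsilon=(-1)^j$, $\Pi=\{|\arg(\epsilon t-R)|<3\pi/4\}$ and
\[
D=\{t\in\Pi,\ |\Im y|<\eta\}.
\]
\item \emph{Strong twist, $j\in J\Z$.} Let $\epsilon$ be the sign of $u^{-k}$ on the ray. Set
\[
\Pi=\{\epsilon\Re t>R,\ |\Im t|<\eta|\Re t|^{1/k}\},\qquad D=\{t\in\Pi,\ |\Im y|<\eta\}.
\]
\item \emph{Strong twist, $j$ even, $j\notin J\Z$.} Set $\epsilon=1$ and, with the sign of $\Im u^{-k}$ on the ray,
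\[
\Pi=\{\pm\Im t>R\},\qquad D=\{t\in\Pi,\ |\Im\theta|<\eta\}.
\]
\item \emph{Strong twist, $j$ odd.} Let $\sigma$ be the sign of $h$ at the end of the ray. Near $0$, the function $P$ is injective on the sector $|\arg u+j\pi/J|<3\pi/2J$, and its image contains the half-plane $\{\sigma\Im P>R-\eta\}$. Let $\Sigma$ be the preimage of this half-plane. Set
\[
\Pi=t(\Sigma),\qquad D=\{t\in\Pi,\ |\Im\theta|<\eta,\ \sigma\Im y<-R\}.
\]
The direction $\epsilon$ is given by the next lemma.
\end{enumerate}

\begin{lemma}\label{lemgeom}
Each $D$ lies in a cone independent of $R$, and $\Pi+\epsilon\subset\Pi$. In case (c), $h$ maps each horizontal line of $\Pi$ monotonically onto $\R$. In case (d), $t$ is injective on $\Sigma$, and $(\Im t,\sigma h)$ is a diffeomorphism from $\Pi$ onto $\R\times(R-\eta,+\infty)$. Moreover $\Pi$ meets each horizontal line in a half-line, of a fixed direction $\epsilon$, along which $\sigma h$ increases.
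\end{lemma}

\begin{proof}
In case (a), $h=-p_k\arg u$ is bounded. In case (b), $h$ is bounded because it is constant on the ray and $\vartheta=O(|t|^{-1/k})$. For the other cases we use that $\vartheta$ is real and $\vartheta'(0)\neq0$, which gives
\begin{equation}\label{eqdh}
\frac{\partial h}{\partial\Re t}=\Im\vartheta(u)=\Big(\frac{p_1}k+o(1)\Big)\Im u .
\end{equation}

In case (c) we may assume $0<j=2l<J$, by symmetry. Up to a small angle, $\Pi$ corresponds to the sector $l\pi/k<-\arg u<(l+1)\pi/k$. As $1\le l\le k-2$, its closure contains no real direction. So \eqref{eqdh} has constant sign and modulus at least $c|t|^{-1/k}$, which is not integrable.

In case (d), $h$ is constant on each real ray and $P'=O(|u|^{-k})$. For large $R$ it follows that $|\Im u|\ge c|u|^k$ on $\Sigma$. Using $P$ as a coordinate on $\Sigma$, we get
\[
\Big|\frac{\partial\Im t}{\partial\Re P}\Big|=\frac{|\Im\vartheta|}{|\vartheta|^2}\ge c'|u|^{k-2}\ge\frac{c''}{|P|}.
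\]
Thus $\Im t$ maps each level curve of $h$ diffeomorphically onto $\R$, and $(\Im t,h)$ are global coordinates on $\Sigma$. Along a level curve of $\Im t$, the function $\Re t$ is strictly monotone by \eqref{eqdh}, in a direction independent of the curve. It is unbounded as $\sigma h\to+\infty$. This proves the remaining assertions.
\end{proof}

Since $\vartheta$ is small, the $10$-neighbourhood of $D_j(\eta,R+30)$ lies in $D_j(\eta+30,R)$. With such margins, holomorphic maps of displacement at most $1/10$ can be composed, and can be inverted by the contraction principle. We shall do this without further comment.

Let $d(t)$ be the distance from $0$ to the half-line $t+\epsilon\R_{\ge0}$. A function on $D$ is \emph{evanescent} if it is bounded and tends to $0$ uniformly as $d(t)\to\infty$. In cases (c) and (d), it suffices to check this limit in two regimes:
\begin{equation}\label{eqregimes}
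|\Im t|\to\infty;\qquad\text{or}\qquad\Im t\text{ bounded and }\epsilon\Re t\to+\infty .
\end{equation}
In the second regime, $|h|\to\infty$.

\subsection{A difference equation without small divisors}

Let $M_n(t)$ be the supremum of $|e^{2\pi iny}|$ on the fibre of $D$ over $t$. For $f=\sum f_n(t)e^{2\pi iny}$ holomorphic on $D$, set
\[
\|f\|=\sum_{n\in\Z}\sup_\Pi|f_n|M_n .
\]
The functions of finite norm form a Banach algebra $\gA$, and $\sup|f|\le\|f\|$.

\begin{lemma}\label{lemsolve}
If $t^3g\in\gA$, the equation $f\circ N-f=g$ on $D\cap N\ii D$ has an evanescent solution $f\in\gA$, depending linearly on $g$, with $\|f\|\le C\|t^3g\|$. The constant $C$ is independent of $R$ and $\om$.
\end{lemma}

\begin{proof}
For each $n$ we must solve
\begin{equation}\label{eqmode}
\la^nf_n(t+1)-f_n(t)=g_n(t).
\end{equation}
Assume $|g_n|M_n\le|t|^{-3}$. It is enough to obtain $|f_n|M_n\le C$ uniformly in $n$, with $|f_n|M_n\to0$ as $d(t)\to\infty$. Two formal solutions are
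\[
-\sum_{l\ge0}\la^{nl}g_n(t+l)\qquad\text{and}\qquad\sum_{l<0}\la^{nl}g_n(t+l).
\]

\emph{1. Suppose that $M_n$ is non-decreasing in the direction $\epsilon$.} The sum taken in that direction satisfies
\[
|f_n(t)|M_n(t)\le\sum_{l\ge0}|t+\epsilon l|^{-3}\le Cd(t)^{-2}.
\]
This settles (a) and (b), where $M_n$ is constant. In case (c), $M_n=e^{2\pi(nh+|n|\eta)}$, so it settles $n=0$ and one sign of $n$. In case (d) it settles $\sigma n\ge0$, for which $M_n=e^{2\pi|n|(\sigma h+\eta)}$.

\emph{2. The other sign in case (c).} We sum in the direction $-\epsilon$ and get
\begin{equation}\label{eqratio}
|f_n(t)|M_n(t)\le\sum_l|t+l|^{-3}\,\frac{M_n(t)}{M_n(t+l)},
\end{equation}
where all the ratios are at most $1$. This is bounded, and tends to $0$ in the first regime of \eqref{eqregimes}. In the second regime, the terms with $|t+l|>L$ contribute $O(L^{-2})$. The others tend to $0$, because $M_n(t)\to0$.

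\emph{3. Case (d) with $\sigma n<0$.} Here
\[
M_n=\exp\big(-2\pi|n|\max(\sigma h-\eta,R)\big).
\]
This weight increases towards the boundary of $\Pi$, so the sum we would like to use leaves $\Pi$. We cut it off in the band $\mathcal B=\{R\le\sigma h\le R+1\}$, where $M_n$ is constant and maximal.

Let $\chi$ be a smooth function of $h$ with values in $[0,1]$, equal to $1$ to the left of $\mathcal B$ and to $0$ to its right. We can take $|\bar\partial\chi|\le1$, since $\vartheta$ is small. Let $\delta\in(0,1)$ be the fractional part of $-n\om$, and consider the classical kernel
\[
\mathcal K(s)=\frac{2i\,e^{2\pi i\delta s}}{e^{2\pi is}-1}.
\]
It satisfies $\la^n\mathcal K(s+1)=\mathcal K(s)$ and has residue $\la^{nl}/\pi$ at $s=-l$. Moreover $|\mathcal K(s)|\le C(1+\operatorname{dist}(s,\Z)\ii)$, uniformly in $\delta$. Put $G=g_n\bar\partial\chi$, extended by zero, and
\[
f_n(t)=-\sum_{l\ge0}\la^{nl}(\chi g_n)(t+l)+\sum_{l<0}\la^{nl}\big((1-\chi)g_n\big)(t+l)+\int_{\mathcal B}\mathcal K(t-s)G(s)\,dA(s).
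\]
Terms with $t+l\notin\Pi$ are omitted. The corresponding cut-off factor already vanishes near $\partial\Pi$, so both sums are smooth and locally finite.

The three terms solve \eqref{eqmode} with right-hand sides $\chi g_n$, $(1-\chi)g_n$ and $0$. The $\bar\partial$ of the two sums together is $-\sum_{l\in\Z}\la^{nl}G(t+l)$, and that of the integral is its opposite. So $f_n$ is a holomorphic solution.

A non-zero term of the sums has $\sigma h(t+l)\le\max(\sigma h(t),R+1)$, hence $M_n(t+l)\ge M_n(t)$. The sums are therefore handled as in \eqref{eqratio}. The integral, multiplied by $M_n(t)$, is at most
\[
\frac{M_n(t)}{\max M_n}\int_{\mathcal B}|\mathcal K(t-s)|\,|s|^{-3}dA(s).
\]
Summing over unit squares, we see that the last integral is uniformly bounded and that $\{|s|>L\}$ contributes $O(1/L)$ to it. It tends to $0$ in the first regime, since $\mathcal K(s)\to0$ as $|\Im s|\to\infty$. In the second regime the factor $M_n(t)$ tends to $0$.
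\end{proof}

\subsection{Existence and uniqueness of charts}

\begin{definition}
A \emph{chart of index $j$} for $F$ is a holomorphic map $\Phi$ on some $D=D_j(\eta,R)$, with evanescent displacement, such that $\Phi\circ F=N\circ\Phi$ on $D\cap F\ii D$.
\end{definition}

\begin{proposition}\label{propchart}
Given $j$ and $\eta$, for large $R$ there is a chart $\Phi_j$ on $D_j(\eta,R)$ with displacement at most $1/10$. Two charts of the same index agree on their common domain. If $u\circ F$ depends only on $u$, then the first component of $\Phi_j$ depends only on $t$.
\end{proposition}

\begin{proof}
We look for the inverse $H=\ID+f$. The equation $F\circ H=H\circ N$ reads
\[
f\circ N-f=E\circ(\ID+f)=\sum_{\nu\in\Z_{\ge0}^2}\frac{\partial^\nu E}{\nu!}f^\nu .
\]
By \eqref{eqE}, the supremum of $|t^3E|$ on the $10$-neighbourhood of $D$ is $o(1)$ as $R\to\infty$. Cauchy's estimates, for the derivatives and for the Fourier coefficients, give $\|t^3\partial^\nu E/\nu!\|=o(1)$ uniformly in $\nu$. Hence $f\mapsto t^3\,E\circ(\ID+f)$ has size and Lipschitz constant $o(1)$ on the ball of radius $1/2$ of $\gA^2$.

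Lemma~\ref{lemsolve} and the contraction principle give an evanescent solution with $\|f\|=o(1)$. We take $\Phi_j=H\ii$, having started from a larger $\eta$. The last assertion holds because each step preserves the property that the first component is independent of $y$.

Let $\Phi$ be another chart. On a smaller domain of the same kind, $\psi=(\Phi-\Phi_j)\circ H$ is evanescent and $N$-invariant. Its Fourier coefficients satisfy $\la^n\psi_n(t+1)=\psi_n(t)$, so $|\psi_n|$ is $1$-periodic. We follow the three cases of the previous proof.

In the first case, $|\psi_n|M_n\to0$ in the direction $\epsilon$, which forces $\psi_n=0$. In the second, $|\psi_n|M_n$ is bounded while $M_n\to\infty$ in the direction $-\epsilon$, with the same conclusion. In the third, the functional equation extends $\psi_n$ to an entire function. This function is bounded on $\mathcal B$, and $\mathcal B$ contains a unit segment of every horizontal line. It is therefore bounded on $\C$, hence constant, hence zero because $\la^n\ne1$.

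Thus $\psi=0$. The intersection of two domains of index $j$ is connected, so we conclude by analytic continuation.
\end{proof}

Consider the maps $\iota(r,\theta)=(\bar r,\bar\theta)$ and $\varpi(r,\theta)=(e^{-i\pi}r,\theta+\frac12)$. The second one covers the identity of $\C^2$. Both commute with $F$ and $N$, and they act on $(t,y)$ by complex conjugation and by a translation respectively. Uniqueness gives
\begin{equation}\label{eqsym}
\Phi_{-j}=\iota\circ\Phi_j\circ\iota,\qquad\Phi_{j+2J}=\varpi\circ\Phi_j\circ\varpi\ii .
\end{equation}
By \eqref{eqlim}, the restriction of $\Phi_0$ to the real plane is the smooth conjugacy of Theorem~\ref{thmC}.

\subsection{The invariants}\label{secinv}

We cover the cone $\{|\Im\theta|<1,\ 0<|r|<r_0\}$ by pieces $K_j$; only finitely many indices will be needed. With $a_j=|\arg u+j\pi/J|$, the piece $K_j$ is defined by
\[
\begin{array}{ll}
a_j<3\pi/5J&\text{(weak twist)},\\[.5ex]
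a_j<\pi/J\ \text{ and }\ |h|<2\varrho&\text{(strong twist, $j$ even)},\\[.5ex]
a_j<3\pi/2J\ \text{ and }\ \sigma h>\varrho&\text{(strong twist, $j$ odd)}.
\end{array}
\]
We choose $\varrho$ large and then $r_0$ small. The pieces cover the cone, and only consecutive ones meet. For strong twist, this follows from $P\sim p_1u^{1-k}/(k-1)$.

The $10$-neighbourhood of $K_j$ lies in the domain of a chart $\Phi_j$. In case (d) this is ensured by the choice of $\varrho$, and in cases (a) and (c) by that of $r_0$. In case (b), the bound on $h$ gives $\Im u=O(|u|^k)$, hence $\Im t=O(|t|^{1/k})$, and it suffices to take $\eta$ large in terms of $\varrho$.

On $O_j=K_j\cap K_{j+1}$, the function $\Im y$ is bounded, and $\Im t$ tends to $+\infty$ or to $-\infty$ as $r\to0$. This sign defines $Z_j$. The projection $t(O_j)$ meets every horizontal line far enough on that side in an interval of length greater than $1$. Indeed, it is asymptotically a sector for weak twist, and it is one end of the band $\{\varrho<\sigma h<2\varrho\}$ for strong twist.

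The \emph{transition map}
\[
W_j=\Phi_j\circ\Phi_{j+1}\ii
\]
is defined on the $5$-neighbourhood of $O_j$ and commutes with $N$. Let $\psi_n(t)$ be the Fourier coefficients in $y$ of its displacement. Then $e^{2\pi in\om t}\psi_n(t)$ is $1$-periodic, so it extends to a half-plane, and $\psi_n=\sum_mC^j_{mn}e^{2\pi i(m-n\om)t}$. Since $\psi_n\to0$ as $|\Im t|\to\infty$, only indices in $Z_j$ occur. This is \eqref{eqW}.

By uniqueness of the charts and analytic continuation, the coefficients do not depend on $\eta,R,\varrho,r_0$. By \eqref{eqsym}, the maps $W_0,\dots,W_{J-1}$ determine all the others.

Let $\Psi=\ID+O(|z|^{2k+2})$ be an analytic conjugacy between prepared germs $F$ and $F'$. Its displacement is $O(|r|)$ on cones, so $\Phi'_j\circ\Psi$ is a chart for $F$. Hence $\Phi_j'\circ\Psi=\Phi_j$ and $W_j'=W_j$. We can therefore define $C(F,\ph)$ by means of any preparation of $(F,\ph)$. This also proves the ``only if'' part of Theorem~\ref{thmA}(i).

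Finally, conjugating a prepared germ by a real translation conjugates its charts in the same way. Thus
\begin{equation}\label{eqaction}
C^j_{mn}(F,S_{a,b}\circ\ph)=e^{-2\pi i(ma+n(b-\om a))}\,C^j_{mn}(F,\ph).
\end{equation}

\section{Completeness of the invariants}\label{seccomplete}

\subsection{From the cone to a neighbourhood of the origin}

\begin{lemma}\label{lemconv}
Let $f=\sum f_{ab}z^aw^b$ be a formal series. Suppose that, for each real $\theta$, the series $f(re^{2\pi i\theta},re^{-2\pi i\theta})$ converges for $|r|<r_0$ and its sum is bounded by $L$. Then $|f_{ab}|\le Lr_0^{-a-b}$.
\end{lemma}

\begin{proof}
Cauchy's inequality bounds $\sum_{a+b=d}f_{ab}e^{2\pi i(a-b)\theta}$ by $Lr_0^{-d}$. The $f_{ab}$ are the Fourier coefficients of this function of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(i)--(iii)]
(i) Let $F$ and $F'$ be prepared and have the same invariants. Then $W_j=W'_j$ for all $j$. So the maps
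\[
\Psi_j=(\Phi'_j)\ii\circ\Phi_j
\]
agree on the overlaps $O_j$. By \eqref{eqsym}, $\Psi_{2J}$ and $\Psi_0$ induce the same map in $\C^2$. We obtain a single-valued holomorphic map $\Psi$ on
\[
\{0<|zw|<r_0^2,\ e^{-4\pi}<|z/w|<e^{4\pi}\}.
\]
Its displacement is less than $1$, so it is bounded as a map to $\C^2$.

For real $\theta$, the function $r\mapsto\Psi(re^{2\pi i\theta},re^{-2\pi i\theta})$ thus extends holomorphically to $|r|<r_0$, with a bound independent of $\theta$. For $r>0$ it is a restriction of the smooth germ $(\Phi_0')\ii\circ\Phi_0$, whose Taylor series is $\ph'^{-1}\circ\ph$. By Lemma~\ref{lemconv}, this series converges.

(ii) By Lemma~\ref{lemformal}, the formal conjugacies from $F$ to $F'$ are the $\ph'^{-1}\circ S_{a,b}\circ\ph$ with $a,b$ real. Apply (i) and \eqref{eqaction}.

(iii) Put $\Psi^\beta=\ph\ii\circ S_{0,\beta}\circ\ph$ for $\beta\in\R/\Z$. If $F$ is an analytic normal form, then $\ph$ commutes with rotations, so each $\Psi^\beta$ is a rotation. By (i) and \eqref{eqaction}, $C^j_{mn}=0$ for $n\ne0$.

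Conversely, assume that these coefficients vanish and that $F$ is prepared. The maps $\Phi_j\ii\circ S_{0,\beta}\circ\Phi_j$ glue as in (i), and Lemma~\ref{lemconv} bounds the coefficients of $\Psi^\beta$ uniformly in $\beta$. Bochner's average $\Theta=\int_0^1e^{-2\pi i\beta}\Psi^\beta\,d\beta$ therefore converges. It is tangent to the identity and conjugates each $\Psi^\beta$ to $S_{0,\beta}$. Since $F$ commutes with the $\Psi^\beta$, it is a normalization.
\end{proof}

\subsection{The invariant foliation}\label{secfol}

A real series $L=z\bar z+O(|z|^3)$ is \emph{admissible} if $L\circ F=\Gamma\circ L$ for some series $\Gamma$. We use the following results of \cite[\S\S2--3]{CSW}.

\begin{enumerate}[(1)]
\item $F$ has a convergent geometric normalization if and only if some admissible series converges.
\item If $L$ is admissible, the admissible series are the $g\circ L$, with $g$ real and tangent to the identity.
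\item Let $\tau(x)=-x+\cdots$ be the unique series of this form such that $L(\tau(x),\tau(x))=L(x,x)$. There is an admissible $L_F$, called balanced, with $L_F(x,x)=-x\tau(x)$.
\item If $\Phi$ is tangent to the identity and $|\Phi|^2$ is a series in $u$, then $\Phi=z\,\alpha(u)e^{2\pi i\beta(z,\bar z)}$ with $\alpha$ and $\beta$ real series.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmA}(iv)]
If a geometric normalization converges, we may assume that $u\circ F$ depends only on $u$. By (2) and (4), $\ph$ is a constant multiple of some $z\,\alpha(u)e^{2\pi i\beta}$. Truncating $\alpha$ and $\beta$, we prepare $F$ by a change of variable which preserves the foliation by circles. By Proposition~\ref{propchart}, the first component of each $W_j$ depends only on $t$. This means $A^j_{mn}=0$ for $n\neq0$.

Conversely, assume this condition, with $F$ prepared. Let $T_j(r,\theta)$ be the first component of $\Phi_j$. Near $O_j$, the function $T_j$ is a function of $T_{j+1}$. For $(r,\theta)\in K_j$ with $\theta$ real, Rouch\'e's theorem in the variable $t$ gives a unique $\ell=\ell(r,\theta)$ near $r$ such that
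\[
T_j(\ell,0)=T_j(r,\theta),\qquad|t(\ell^2)-t(r^2)|<1 .
\]
It is holomorphic in $r$. On $O_j$, the solution for $j+1$ is also the solution for $j$. By \eqref{eqsym}, applied twice, $\ell$ is single-valued for $0<|r|<r_0$. As $\ell/r\to1$ uniformly, it extends to $r=0$ and is bounded uniformly in $\theta$.

For $r>0$, the number $\ell$ is real by \eqref{eqsym}. On the real plane $T_0=t\circ|\Phi_0|^2$, where $\Phi_0$ is viewed as a smooth map to $\C$. So $|\Phi_0|^2$ takes the same value at $\ell$ and at $re^{2\pi i\theta}$. Passing to Taylor series in $r$,
\[
L\big(\ell(r,\theta),\ell(r,\theta)\big)=L(re^{2\pi i\theta},re^{-2\pi i\theta})
\]
for $L=|\ph|^2$, and hence for $L=L_F$ by (2). The right-hand side is invariant under $(r,\theta)\mapsto(-r,\theta+\frac12)$. It follows that $\ell(-r,\theta+\frac12)=\tau(\ell(r,\theta))$, and (3) gives
\[
L_F(re^{2\pi i\theta},re^{-2\pi i\theta})=-\ell(r,\theta)\,\ell(-r,\theta+\tfrac12).
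\]
Lemma~\ref{lemconv} shows that $L_F$ converges, and (1) concludes the proof.
\end{proof}

\section{The moduli space and the Bruno condition}\label{secmoduli}

For any $F\in\Fom$ there is a unique formal curve
\begin{equation}\label{eqgamma}
\gamma_F(z)=(z,0)+O(z^2)\qquad\text{such that}\qquad F\circ\gamma_F(z)=\gamma_F(\la z),
\end{equation}
because $\la^n\notin\{\la,\bar\la\}$ for $n\ge2$. Its convergence is invariant under analytic conjugacy. In the rest of this section, $N$ has weak twist.

\subsection{Realization}

The following statement contains Theorem~\ref{thmB}(i). Its proof adapts the gluing method of \cite{M,MR} to cocycles which need not be flat along the axes.

\begin{proposition}\label{propreal}
Each element of $\gM$ equals $C(F,\ph)$ for some analytic $F$ such that $\gamma_F$ converges.
\end{proposition}

\begin{proof}
\emph{1. Size of the cocycle.} For $0\le j<k$, define $W_j=\ID+E_j$ by \eqref{eqW}. Let $s=(-1)^j\Im t$ be large and put $\xi=|\delta|s$. We have $(\xi/|n|)^{|n|}\le\xi e^\xi$, also for $n=0$, since then $\xi\ge1$. By \eqref{eqM}, the term $(m,n)$ of $E_j$ is at most
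\begin{equation}\label{eqterm}
K\big(Ks^{-1/2k}e^{2\pi|\Im y|}\big)^{|n|}\,\xi^{1/2k}e^{-4\xi}.
\end{equation}

For $j\in\Z/2k\Z$, let
\[
U_j=\{0<|u|<u_0,\ |\arg u+j\pi/k|<7\pi/8k\},
\]
and let $V_j$ be the part of $U_j\cap U_{j+1}$ between rays $j$ and $j+1$. Denote by $\hat U_j,\hat V_j$ their preimages in the bidisc $\{|z|,|w|<\rho\}$, where $u_0<\rho^2$. On the $10$-neighbourhood of $\hat V_j$ we have $s\asymp|u|^{-k}$, and the bracket in \eqref{eqterm} is $O(\max(|z|,|w|))$. Fix $\rho$ so that this bracket is at most $1/2$. Then, within distance $10$ of a point of $\hat V_j$,
\[
|E_j|\le\Omega(|u|),\qquad\Omega(x):=C\sum_{(m,n)\neq(0,0)}2^{-|n|}\big(|\delta|x^{-k}\big)^{1/2k}e^{-c|\delta|x^{-k}} .
\]
For fixed $n$, the numbers $\delta$ form an arithmetic progression of step $1$ which avoids $0$. So the sum over $m$ tends to $0$ exponentially fast as $x\to0$. Its supremum on $(0,1]$ and its integral against $dx/x$ are bounded independently of $n$. Therefore
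\begin{equation}\label{eqDini}
\lim_{x\to0}\Omega(x)=0,\qquad\int_0^1\Omega(x)\,\frac{dx}x<\infty .
\end{equation}
On a cone the bracket in \eqref{eqterm} is $O(|r|)$, so there $E_j$ is flat, that is, $O(|r|^M)$ for every $M$.

\emph{2. The linear problem.} Expand holomorphic functions on these sets as
\[
f=\sum_{n\ge0}f_n(u)z^n+\sum_{n>0}f_{-n}(u)w^n,\qquad\text{and put}\quad|f|_u=\sum_n|f_n(u)|\rho^{|n|}.
\]
This norm is submultiplicative. Given $I_j$ on $\hat V_j$ with $|I_j|_u\le\Omega(|u|)$, we solve $f^j-f^{j+1}=I_j$ with $f^j$ holomorphic on $\hat U_j$.

Choose smooth functions $\chi_j$ of $\arg u$ on $V_j$, equal to $0$ near the side closer to ray $j$ and to $1$ near the other side, with $\chi_{-j-1}(u)=1-\chi_j(\bar u)$. Define $b^j$ as $\chi_jI_j$ over $V_j$, as $(\chi_{j-1}-1)I_{j-1}$ over $V_{j-1}$, and as $0$ over the rest of $U_j$. The derivatives $\partial b^j/\partial\bar u$, taken coefficient by coefficient, glue to a function $G$ with $|G|_u\le C\Omega(|u|)/|u|$. A solution is given by
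\begin{equation}\label{eqCousin}
f^j_n(u)=b^j_n(u)-\frac1\pi\int_{|v|<u_0}\frac{G_n(v)}{u-v}\,dA(v).
\end{equation}
Splitting the integral according to whether $|u-v|<|v|/3$, we find
\[
|f^j|_u\le C\Big(\sup_{x<u_0}\Omega(x)+\int_0^{u_0}\Omega(x)\frac{dx}x\Big).
\]
By \eqref{eqDini}, this tends to $0$ with $u_0$. If $I_{-j-1}=-\tilde I_j$, then $f^{-j}=\widetilde{f^j}$.

\emph{3. The nonlinear problem.} Consider families $(f^j)$ of $\C^2$-valued functions with $f^{-j}=\widetilde{f^j}$ and $|f^j|_u\le1/2$. Associate with such a family the jumps
\[
I_j=E_j\circ(\ID+f^{j+1}),\qquad I_{-j-1}=-\tilde I_j\qquad(0\le j<k).
\]
As in Proposition~\ref{propchart}, their size and Lipschitz constant are at most $C\Omega(|u|)$. For small $u_0$, Step~2 defines a contraction. Its fixed point gives maps $\Phi_j=\ID+f^j$, of small displacement, such that $\Phi_j=W_j\circ\Phi_{j+1}$.

The $W_j$ commute with $N$, so the maps $\Phi_j\ii\circ N\circ\Phi_j$ agree on the overlaps. After reducing $\rho$ and $u_0$, they define a bounded holomorphic map $F$ on $\{|z|,|w|<\rho,\ 0<|u|<u_0\}$. It extends across the axes by Riemann's theorem. It fixes $0$, and it is real by symmetry.

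\emph{4. Identification of the invariants.} The jumps are flat on $\{|z|=|w|\}$, so each $b^j_n$ and each $G_n$ is flat at $u=0$. Expanding the kernel in \eqref{eqCousin} in powers of $u$, we see that $f^j_n$ has an asymptotic expansion independent of $j$. Since $|f^j_n|\le\rho^{-|n|}$, the $f^j$ have a common asymptotic expansion $(\hat a,\hat b)\in\C[[z,w]]^2$ on cones, and $\hat b(z,0)$ converges.

Hence, as maps to $\C^2$, the $\Phi_j$ are asymptotic on cones to the real formal diffeomorphism $\ph(x)=S_{\hat a(x),\hat b(x)}(x)$, whose linear part is a rotation. We get $\ph\circ F=N\circ\ph$, and in particular $F\in\Fom$. If $\Theta$ is the $10k$-jet of $\ph$, the maps $\Phi_j\circ\Theta\ii$ are charts of the prepared germ $\Theta\circ F\circ\Theta\ii$. Their transition maps are the $W_j$, as required.

Finally, $\ph(z,0)=(ze^{2\pi i\hat b(z,0)},0)$ converges. So $\gamma_F$, which is its inverse up to a rotation of the variable, converges too.
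\end{proof}

\subsection{Proof of Theorem~\ref{thmB}(ii)}

Suppose that $\om$ is a Bruno number. The space $\gM$ is invariant under \eqref{eqaction}, so we may choose the coordinates freely. By Lemma~\ref{lemprep}, we may assume that $F(z,w)=N(z,w)(1+u^{5k}a(z,w))$ with $a$ holomorphic. The estimate \eqref{eqE} then holds on a whole bidisc minus the axes.

With $\Pi$ as in (a), replace $D$ by
\[
\Big\{t\in\Pi,\ |\Im y|<\frac1{4\pi k}\log\frac{d(t)}{R_0}\Big\},\qquad1\ll R_0\ll R .
\]
On its $10$-neighbourhood, $|z|$ and $|w|$ are $O(R_0^{-1/2k})$. Its weights $M_n$ are non-decreasing in the direction $\epsilon$, since $d$ is. So the first case of Lemma~\ref{lemsolve} and the existence proof in Proposition~\ref{propchart} apply unchanged. By uniqueness, they extend the chart $\Phi_j$ to a domain of this form.

As $d(t)\ge|\Im t|$, there is an $R_1$ such that $W_j$ has displacement at most $1$ for
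\[
0\le\Re t\le1,\qquad s=(-1)^j\Im t>R_1,\qquad|\Im y|<\frac1{4\pi k}\log\frac s{R_1}.
\]
Consequently $|C^j_{mn}|\le e^{2\pi|\delta|s}(R_1/s)^{|n|/2k}$ for all $s>R_1$. The choice $s=2R_1+|n|/|\delta|$ gives \eqref{eqM}.

Suppose now that $\om$ is not a Bruno number, and take $F(z)=N(z)+\la z^{10k+1}$. This germ is prepared. It preserves the axis $w=0$ and acts on it as $z\mapsto\la z(1+z^{10k})$. By a theorem of Geyer \cite{Ge}, in the form given in \cite[\S4.1]{CSW}, the map $\la z(1+z^d)$ is not analytically linearizable when $d\ge2$ and $\om$ is not a Bruno number. Thus $\gamma_F$ diverges.

If the invariants of $F$ belonged to $\gM$, then Proposition~\ref{propreal} and Theorem~\ref{thmA} would make $F$ analytically conjugate to a germ whose curve \eqref{eqgamma} converges. This is a contradiction. \qed

\section{Divergence for entire maps}\label{secentire}

\subsection{Proof of Theorem~\ref{thmD}}

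The idea of spreading a local conjugacy by means of an entire map is classical in one variable; see Baker \cite{Ba}.

\begin{proposition}\label{propentire}
Let $F\in\Fom$ be entire and not formally linearizable. If $F$ has a convergent normalization, then $\gamma_F$ is entire.
\end{proposition}

\begin{proof}
Write $F\circ H=H\circ G$, where $H$ is tangent to the identity and bounded on $\{|z|,|w|<\rho\}$, and
\[
G(z,w)=(\la a(u)z,\ \bar\la\tilde a(u)w),\qquad a(0)=1,\quad a\not\equiv1 .
\]
Then $\Gamma(u)=ua(u)\tilde a(u)$. Expand $H=\sum_{n\ge0}H_n(u)z^n+\sum_{n>0}H_{-n}(u)w^n$. We have $|H_n|\le C\rho^{-|n|}$ on a small disc.

Let $v_\pm$ be the upper semicontinuous regularization of $\limsup_{n\to+\infty}\frac1n\log|H_{\pm n}|$. Each $v_\pm$ is bounded above, and is subharmonic or identically $-\infty$ \cite[\S3.4]{Ra}. Since $H$ is real, $v_-(u)=v_+(\bar u)$.

For small $u\ne0$ and $|z|$ near $\rho/2$,
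\[
H\big(z',\Gamma(u)/z'\big)=F\big(H(z,u/z)\big),\qquad z'=\la a(u)z .
\]
As $F$ is entire, the outer radius of convergence of the Laurent series over $\Gamma(u)$ is at least $|a(u)|$ times the one over $u$. The same argument applies to $w$. Hence, for small $u\neq0$,
\begin{equation}\label{eqv}
v_+\circ\Gamma\le v_+-\log|a|,\qquad v_-\circ\Gamma\le v_--\log|\tilde a| .
\end{equation}

If $\Gamma=\ID$, this forces $v_+=-\infty$ on the open set $\{|a|>1\}$, which is not empty. If $\Gamma\ne\ID$, put $V=v_++v_-+\log|u|$. By \eqref{eqv}, $V\circ\Gamma\le V$. On a repelling petal of $\Gamma$ we get $V(u)\le V(\Gamma^{-l}(u))\to-\infty$.

In both cases $v_++v_-=-\infty$ on a non-empty open set. So one of $v_\pm$ is identically $-\infty$, and by symmetry both are. In particular $v_+(0)=-\infty$, which means that $\gamma_F(z)=H(z,0)$ is entire.
\end{proof}

Assume that $F$ is as in Theorem~\ref{thmD} and has a convergent normalization. Then $\gamma_F$ is entire.

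In case (i), $|F(x)|\ge2|x|$ for large $x\in\C^2$, so the points with bounded orbit form a bounded set. By \eqref{eqgamma}, this set contains $\gamma_F(\C)$, contradicting Liouville's theorem.

In case (ii), the axis $w=0$ is invariant, so $\gamma_F=(g,0)$ with $g$ entire. If $g(z_1)=g(z_2)$, then $g(\la^lz_1)=g(\la^lz_2)$ for all $l\ge0$. Hence $g(xz_1)=g(xz_2)$ for all $x$, and $z_1=z_2$. Being injective, $g$ is the identity. Thus $Q(z,0)\equiv1$, a contradiction.

For the last assertion, suppose that an admissible series $L$ converges. If $L(z,0)$ had a leading term $cz^n$, admissibility would give $\la^n=1$. So $L$ vanishes on $w=0$, and by symmetry $L=uU$ with $U$ real and $U(0)=1$. Admissibility now reads $A^2\cdot U\circ F=U\cdot\Gamma(L)/L$. The convergent map $\Phi=zU^{(1+ib)/2}$ therefore satisfies
\[
|\Phi|^2=L,\qquad\Phi\circ F=\la\Phi\cdot\big(\Gamma(L)/L\big)^{(1+ib)/2}.
\]
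It is a normalization, which contradicts (ii). \qed

\subsection{Three examples}\label{secex}

Suppose that $\log(F/\la z)=\alpha z+\beta\bar z+\kappa|z|^2+\cdots$, where the omitted terms are multiples of $z^2$, of $\bar z^2$, or of order at least $3$. Conjugating by $z\exp\big(\frac{\alpha z}{1-\la}+\frac{\beta\bar z}{1-\bar\la}\big)$ removes the linear terms of this logarithm and gives
\[
c_1=\kappa+\alpha\beta\frac{\la}{1-\la}+|\beta|^2\frac{\bar\la}{1-\bar\la},\qquad\frac\la{1-\la}=-\frac12+\frac i2\cot\pi\om .
\]
The following statements hold for every irrational $\om$.

\medskip
\textbf{(1)} The quadratic map $\la z(1+\Re z)$ has $c_1=-\frac12$. By Theorem~\ref{thmD}, all its geometric normalizations diverge. By Theorem~\ref{thmC}, it nevertheless has a smooth one, analytic outside $0$.

\medskip
\textbf{(2)} Consider $\la z(1+a|z|^{2d})e^{\pi(z-\bar z)}$, with $a\in\R$ and $d\ge1$. Here $\Im c_1=-\pi^2\cot\pi\om\ne0$. So its normalizations diverge for every $a$, which rules out the exceptional values of \cite[Question~3]{CSW}.

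\medskip
\textbf{(3)} Take any $3$-jet with $\Re c_1\ne0$, and let $\Theta$ be a cubic polynomial which normalizes it up to order $3$. Put
\[
F_1(z)=\la z\exp\big(c_1(|z|^2+\Re z^3)\big).
\]
Then $\Theta\ii\circ F_1\circ\Theta$ has the given $3$-jet, and all its geometric normalizations diverge. The jet in \cite[Question~1]{CSW} is the case $c_1=-1-i\pi^2\cot\pi\om$.

\section{Some questions}\label{secquest}

\noindent\textbf{Question 1.} Theorem~\ref{thmA} leaves out the models for which $p$ vanishes at $0$ to an order strictly between $1$ and $k$. In that case $\Im\vartheta$ vanishes in non-real directions, and Lemma~\ref{lemgeom} fails. Is there still a finite canonical system of transition maps?

\medskip
\noindent\textbf{Question 2.} Which families $C(F,\ph)$ occur for strong twist? For weak twist and non-Bruno $\om$, we only know that they form a set strictly larger than $\gM$. Can this set be described?

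\medskip
\noindent\textbf{Question 3.} Lemma~\ref{lemconv} has analogues in every dimension. Can weakly attracting non-resonant elliptic fixed points of $\R^{2d}$ be classified, with no arithmetic condition, by their dynamics in a single cone?

\appendix
\section{Preparation along the axes}

Preparations of the following kind appear in \cite{Re,CS}. We include a proof which respects the real structure. It rests on P\"oschel's theorem on invariant manifolds \cite{P}, applied to one eigendirection. The divisors involved are $\la^n-\la$ and $\la^n-\bar\la$, and the theorem says that \emph{$\gamma_F$ converges if $F$ is analytic and $\om$ is a Bruno number}.

\begin{lemma}\label{lemprep}
Let $\om$ be a Bruno number and let $F\in\Fom$ be analytic, with model $N$. Then $F$ is analytically conjugate to a germ of the form $N(z,w)(1+u^{5k}a(z,w))$, with $a$ holomorphic.
\end{lemma}

\begin{proof}
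Write $\gamma_F=(\gamma_1,\gamma_2)$. The real change of variable with first component $\gamma_1(z)+\overline{\gamma_2(\bar w)}$ reduces us to a germ which preserves both axes and is linear on them. Then
\begin{equation}\label{eqstep}
F=\la z\exp\big(q(u)+u^la(z,w)\big)
\end{equation}
with $l=0$, $q=0$ and $a(z,0)=0$.

Suppose that \eqref{eqstep} has been reached for some $l\ge0$, with $q$ a polynomial and $q(0)=0$. Let $a_{nn'}$ be the Taylor coefficients of $a$, and put
\[
b(z,w)=\sum_{n\ge1}\Big(\frac{a_{n0}z^n}{1-\la^n}+\frac{a_{0n}w^n}{1-\bar\la^n}\Big).
\]
This series converges, since the Bruno condition gives $|1-\la^n|\ge e^{-Cn}$. As $F$ is linear modulo $u$, we have $a+b\circ F-b\equiv a_{00}$ modulo $u$. Conjugating by $z\exp(u^lb)$ therefore gives \eqref{eqstep} with $l+1$ in place of $l$, and $q+a_{00}u^l$ in place of $q$.

We stop at $l=5k$. The normal form $\la ze^{q(u)}$ has the same $10k$-jet as $F$. By Lemma~\ref{lemformal}, it is conjugate to $N$ by a formal map $z\mapsto zg(u)$. A sufficiently long truncation of $g$ gives the required form.
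\end{proof}

\end{document}
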